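# Sharp dimension thresholds in the Bernstein–von Mises theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katsevich proved the Bernstein–von Mises (BvM) theorem for generalized linear models and multinomial data under the condition $d^2\ll n$, up to model-dependent factors. We prove a sharper general bound, together with lower bounds valid against every Gaussian.

- For log-concave exponential families, the BvM theorem holds when $d\ll n$. This is optimal.
- For logistic regression with Gaussian design and fixed nonzero signal strength, the posterior is asymptotically Gaussian if and only if $d\ll n^{2/3}$. The Gaussian can be centred at the maximum likelihood estimator (MLE) if and only if $d\ll n^{1/2}$.
- For multinomial data, the condition $d^2\ll n\theta^*_{\min}$ improves to $d\ll n\theta^*_{\min}$.

## 1. Previous results and what is new

Let $\pi$ be the posterior of $\theta\in\mathbb R^d$ given $n$ observations. Let $\theta^*$ be the true parameter, $\hat\theta$ the MLE, and $J$ the Fisher information of the whole sample at $\theta^*$. The BvM theorem says that $\pi$ is close in total variation (TV) to
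$$\gamma^*=N(\hat\theta,J^{-1}).$$

Early results in growing dimension needed at least $d^3\ll n$ [Gh, BG, Sp]. The best previous BvM theorem that I know for the models above is Katsevich's [K1], which needs $d^2\ll n$ up to model-dependent factors. That paper leaves open whether this condition is necessary.

The same scale $d/\sqrt n$ governs the known bounds for the Laplace approximation [KGB, K2] and for Gaussian variational inference [KR]. Versions with an effective dimension are in [KS]. Lower bounds for the Laplace approximation are given in [K2], with a numerical step in the case of logistic regression. They concern that particular Gaussian. Further estimates for Dirichlet laws appear in [K2, Ou].

Non-Gaussian refinements are studied in [DPS, K2, SS, KK]. In particular, [KK] passes the barrier $d^2\ll n$ by using polynomial images of Gaussians.

We show that Gaussian approximation itself holds well beyond this barrier. In the table, $V$ is the negative log-likelihood in standardized coordinates. The norm $\|\cdot\|_\star$, defined below, is at most $\sqrt d\,\|\cdot\|_{\rm op}$.

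| Model | Sufficient by [K1] | This paper |
|---|---|---|
| Any canonical GLM | $d\sup\Vert\nabla^3V\Vert_{\rm op}\to0$ | $\sqrt d\sup\Vert\nabla^3V\Vert_\star\to0$ |
| Log-concave exponential family | $d^2\ll n$ | $d\ll n$, optimal for the class |
| Logistic, any Gaussian allowed | $d^2\ll n$ | $d^{3/2}\ll n$, necessary and sufficient |
| Logistic, centred at the MLE | $d^2\ll n$ | also necessary, with the exact limiting error |
| Multinomial | $d^2\ll n\theta^*_{\min}$ | $d\ll n\theta^*_{\min}$, optimal rate for balanced cells |

**Ideas taken from elsewhere.** The log-Sobolev inequality was used for this problem in [De, KGB, K1]. Applying the Poincaré inequality to a gradient is in the spirit of [Ch], and our use of a martingale embedding is in the spirit of [EMZ]. The corrected centre below is the mean correction of [K2], where the leading cubic term of the Laplace error is also identified. The norm $\|\cdot\|_\star$ and its connection with the Kannan–Lovász–Simonovits (KLS) problem appear in [El, LLV].

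## 2. Results

### Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Hilbert–Schmidt norm of a matrix or tensor, and $\|\cdot\|_{\rm op}$ for the operator norm. For a symmetric 3-tensor $T$, a vector $u$ and a matrix $A$, put
$$T[u]_{ij}=\sum_kT_{ijk}u_k,\qquad T[A]_i=\sum_{j,k}T_{ijk}A_{jk},$$
$$\|T\|_\star=\sup_{|u|=1}\|T[u]\|=\sup_{\|A\|=1}|T[A]|.$$
Then
$$\|T\|_{\rm op}\le\|T\|_\star\le\sqrt d\,\|T\|_{\rm op},\qquad \|T\|_\star\le\|T\|\le\sqrt d\,\|T\|_\star .$$

The Hellinger metric is defined by $H(\mu,\nu)^2=1-\int\sqrt{d\mu\,d\nu}$. It satisfies
$$H^2\le{\rm TV}\le\sqrt2\,H,\qquad 2H^2\le{\rm KL}.$$
Let $H(\pi,\mathcal G)$ be the infimum of $H(\pi,\gamma)$ over all Gaussians $\gamma$. The letters $c,C$ denote positive absolute constants unless stated otherwise.

Lemma 6 defines a universal nondecreasing 1-Lipschitz function $\varphi:\mathbb R\to[0,1)$ with
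$$\varphi(t)\ge c\min(t,1),\qquad \lim_{t\to\infty}\varphi(t)=1 .$$

### A deterministic two-sided theorem

Let $\Theta\subset\mathbb R^d$ be open and convex, containing $B=\{|x|\le R\}$. Let $V\in C^3(\Theta)$ be convex. Let $p\ge0$ be a possibly improper prior density such that
$$\log p\text{ is finite and $L$-Lipschitz on }B,\qquad \sup_\Theta p\le e^Mp(0).$$
Set
$$S=-\nabla V(0),\qquad \rho=\sqrt d+|S|,\qquad \eta=\sup_B\|\nabla^2V-I\|_{\rm op},\qquad \zeta=L+e^{-cR^2}.$$

**Theorem 1.** There is an absolute $c_0>0$ with the following property. Suppose
$$\rho+\sqrt M\le c_0R,\qquad \eta\le c_0,\qquad \sup_B\|\nabla^3V\|_{\rm op}\le1,\qquad L\le1. \tag{A}$$
Then $\pi\propto pe^{-V}$ is well defined and $V$ has a unique minimizer $\hat x$. Put
$$\hat A=\nabla^2V(\hat x),\qquad \tilde x=\hat x-\tfrac12\hat A^{-1}\nabla^3V(\hat x)[\hat A^{-1}].$$
Let $\tau$ be the smallest Hilbert–Schmidt norm of an element of the convex hull of $\{\nabla^3V(x):x\in B\}$. For any symmetric 3-tensor $T$, put
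$$b=\tfrac12T[I],\qquad \omega=\sup_B\|\nabla^3V-T\|_\star,$$
$$\epsilon=\|T\|+\|\nabla^2V(0)-I+T[S]\|+\rho\,(\omega+\eta\|T\|_\star).$$
Then:

**(a)** $H(\pi,N(a,\Gamma))\le C(\epsilon+\zeta)$ for $a\in\{\hat x-b,\ \tilde x\}$ and $\Gamma\in\{I,\hat A^{-1}\}$.

**(b)** $H(\pi,\mathcal G)\ge\varphi(\tau-C\eta\epsilon)-C\zeta$.

**(c)** $H(\pi,N(\hat x,\Gamma))\ge\varphi(|b|-C\epsilon)-C\zeta$ for every covariance $\Gamma$.

For example, take $p=1$, $T=0$, and coordinates with $\hat x=0$, $\hat A=I$. Then (a) bounds the Laplace error by
$$C\Big(\sqrt d\,\sup_B\|\nabla^3V\|_\star+e^{-cR^2}\Big).$$
The $C^3$ form of the Laplace bound in [K1] has $d\sup_B\|\nabla^3V\|_{\rm op}$ instead. That result has explicit constants and allows slightly less smoothness than ours. All the statistical models considered here are $C^\infty$.

### Statistical consequences

We use the coordinate $x=J^{1/2}(\theta-\theta^*)$. The function $V$ is the negative log-likelihood, normalized by $V(0)=0$. The quantities $B,L,M,\zeta$ refer to this coordinate. Both $H$ and TV are affine invariant.

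In Theorems 2–4 we assume
$$R\ge C_0\sqrt{d+M},\qquad L\le1,$$
where $C_0$ is a large absolute constant. Existence and uniqueness of the MLE are part of the conclusions.

A sequence of priors is *regular* if $M=O(d)$ and, for each fixed $s$, the Lipschitz constant $L$ for $R=s\sqrt d$ tends to zero (in probability, if the design is random). This is the prior condition of [K1]. The flat prior has $L=M=0$. Asymptotic consequences of Theorems 2–4 follow by letting $n\to\infty$ and then $s\to\infty$.

A *canonical GLM* has independent responses $Y_i\in\mathbb R^k$ with densities $\exp(y\cdot X_i^\top\theta-\psi(X_i^\top\theta))$ relative to a base measure, where $X_i\in\mathbb R^{d\times k}$. As in [K1], the family is full and minimal, its natural parameter space is open, and $J\succ0$.

**Theorem 2 (any GLM).** Suppose $B\subset\Theta$ and $\kappa R\le c_0$, where $\kappa=\sup_B\|\nabla^3V\|_\star$. With probability at least $1-e^{-cR^2}$,
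$$H(\pi,\gamma^*)\le C(\kappa R+\zeta).$$

In this notation, the main term of the GLM theorem of [K1] is $R\sqrt d\sup_B\|\nabla^3V\|_{\rm op}$. The term $\kappa R$ is never larger. It can be smaller by the full factor $\sqrt d$, as the next two theorems show.

**Theorem 3 (log-concave families).** Let $Y_1,\dots,Y_n\in\mathbb R^d$ be i.i.d. with Lebesgue density $e^{\theta^*\cdot y-\psi(\theta^*)}q(y)$, where $q$ is log-concave and the natural parameter space is open. If $R\le c\sqrt n$, then with probability at least $1-e^{-cR^2}$,
$$H(\pi,\gamma^*)\le C\big(R/\sqrt n+\zeta\big).$$
Thus, for regular priors, the BvM theorem holds whenever $d/n\to0$.

Conversely, for $q=\mathbf 1_{[0,\infty)^d}$ and the flat prior, almost surely
$$H(\pi,\mathcal G)\ge\varphi\big(2\sqrt{d/(n+1)}\big)\quad\text{for all }d,n.$$

**Theorem 4 (multinomial data).** Let $(N_0,\dots,N_d)\sim{\rm Multinomial}(n,\theta^*)$, parametrized by the open simplex. Put $\lambda_j=n\theta_j^*$ and $\lambda=\min_j\lambda_j$. If $R\le c\sqrt\lambda$, then with probability at least $1-e^{-cR^2}$,
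$$H(\pi,\gamma^*)\le C\big(R/\sqrt\lambda+\zeta\big).$$
If also $\max_j\theta^*_j\le1/3$, then on the same event
$$H(\pi,\mathcal G)\ge\varphi\Big(c\big(\textstyle\sum_j\lambda_j^{-1}\big)^{1/2}-CR^2/\lambda\Big)-C\zeta .$$

For the flat prior, $\theta_j^*\asymp1/d$ and $\log n\le d=o(\sqrt n)$, take $R=s\sqrt d$ with $s$ a large constant. Both bounds then have order $d/\sqrt n$. In this balanced case [K1] requires $d^3\ll n$.

For the last theorem, let $\psi(t)=\log(1+e^t)$ and
$$X_i\overset{\rm iid}\sim N(0,I_d),\qquad Y_i\mid X_i\sim{\rm Bernoulli}(\psi'(X_i\cdot\theta^*)).$$
Let $\hat J=\sum_i\psi''(X_i\cdot\hat\theta)X_iX_i^\top$. The point corresponding to $\tilde x$ is the statistic
$$\tilde\theta=\hat\theta-\tfrac12\hat J^{-1}\sum_i\psi'''(X_i\cdot\hat\theta)\,(X_i^\top\hat J^{-1}X_i)\,X_i .$$

**Theorem 5 (logistic regression).** Fix $r>0$. Suppose $|\theta^*|=r$, $\log n\le d=o(n)$, and the priors are regular. Take $R=s\sqrt d$ with $s$ a sufficiently large constant, and put
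$$\epsilon_n=\sqrt{d/n}+d^{3/2}/n .$$
The constants below may depend on $r$ and $s$.

**(i)** $H(\pi,N(\tilde\theta,J^{-1}))=O_P(\epsilon_n+L)$.

**(ii)** With probability tending to one, $H(\pi,\mathcal G)\ge\varphi(c\epsilon_n)-C(L+1/n)$.

**(iii)** With $\Phi$ the standard normal distribution function,
$${\rm TV}\big(\pi,N(\hat\theta,J^{-1})\big)=2\Phi\Big(\frac{\beta d}{2\sqrt n}\Big)-1+o_P(1),\qquad \beta=\frac{|\alpha|}{2\alpha_0\sqrt{\alpha_2}}>0.$$
Here $\alpha=\mathbb E[g\psi'''(rg)]$ and $\alpha_j=\mathbb E[g^j\psi''(rg)]$ for $g\sim N(0,1)$.

Statements (i) and (iii) also hold with $\hat J$ in place of $J$.

So there are three regimes:

- If $d\ll n^{1/2}$, the usual BvM theorem holds.
- If $n^{1/2}\ll d\ll n^{2/3}$, the posterior is asymptotically Gaussian, but its TV distance from $\gamma^*$ tends to one.
- If $n^{2/3}\ll d\ll n$, its TV distance from the set of all Gaussians tends to one.

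Part (iii) answers the necessity question of [K1].

## 3. A lower bound against all Gaussians

We say that $\mu$ has Poincaré constant at most $P$ if ${\rm Var}_\mu f\le P\,\mathbb E_\mu|\nabla f|^2$ for locally Lipschitz $f$. Such a measure has finite moments of all orders.

**Lemma 6.** Let $\mu$ have a density and Poincaré constant at most $12$. Let $m$ be its mean and $K=\mathbb E_\mu(x-m)^{\otimes3}$. Then for every Gaussian $\gamma=N(a,\Gamma)$,
$$H(\mu,\gamma)\ge\varphi\big(|m-a|+\|K\|\big).$$

*Proof.* Put $h=H(\mu,\gamma)$. We may assume $h<1$, so $\gamma$ has a density. In this proof, $\lesssim$ hides a factor $C(1-h^2)^{-C}$.

Let $u,v$ be the square roots of the densities of $\mu,\gamma$. For a polynomial $f$, with inner products in $L^2(dx)$,
$$(1-h^2)(\mathbb E_\gamma f-\mathbb E_\mu f)=\langle(f-\mathbb E_\mu f)u,\,v-u\rangle+\langle(f-\mathbb E_\gamma f)v,\,v-u\rangle .$$
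Since $\|u-v\|_{L^2}=\sqrt2h$, this gives the standard estimate
$$|\mathbb E_\mu f-\mathbb E_\gamma f|\lesssim h\Big(\sqrt{{\rm Var}_\mu f}+\sqrt{{\rm Var}_\gamma f}\Big). \tag{1}$$

Next we bound $\Gamma$. Let $f_\mu,f_\gamma$ be the marginal densities in a unit direction $w$. The first has variance at most $12$. Cauchy–Schwarz with weight $1+(t-w\cdot m)^2$ gives $\int\sqrt{f_\mu}\le C$. Projection does not increase Hellinger distance, so
$$1-h^2\le\int\sqrt{f_\mu f_\gamma}\le C(w^\top\Gamma w)^{-1/4}.$$
Hence $\|\Gamma\|_{\rm op}\lesssim1$, and both measures have Poincaré constant $\lesssim1$.

Put $y=x-a$ and $\delta=m-a$. Applying (1) to linear functions gives $|\delta|\lesssim h$. Therefore $\|\mathbb E_\nu yy^\top\|_{\rm op}\lesssim1$ for $\nu\in\{\mu,\gamma\}$.

For a symmetric matrix $A$ with $\|A\|=1$, the Poincaré inequality gives ${\rm Var}_\nu(y^\top Ay)\lesssim1$. By (1), the matrix $\Delta=\mathbb E_\mu yy^\top-\Gamma$ satisfies $\|\Delta\|\lesssim h$.

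Finally, let $A$ be a symmetric 3-tensor with $\|A\|=1$, and put
$$f=\langle A,y^{\otimes3}\rangle-3A[\Gamma]\cdot y .$$
Then $\nabla f=3A[yy^\top-\Gamma]$ and $\nabla^2f=6A[y]$. Two applications of the Poincaré inequality give
$${\rm Var}_\nu f\lesssim|\mathbb E_\nu\nabla f|^2+\mathbb E_\nu\|\nabla^2f\|^2\lesssim1 .$$
Also $\mathbb E_\gamma f=0$ and
$$\mathbb E_\mu f=\langle A,K\rangle+3A[\Delta]\cdot\delta-2\langle A,\delta^{\otimes3}\rangle .$$
By (1), $\|K\|\lesssim h$.

We have proved $|m-a|+\|K\|\le C_1h(1-h^2)^{-C_1}$ for an absolute $C_1\ge1$. Define $\varphi$ on $[0,\infty)$ as the inverse of $h\mapsto C_1h(1-h^2)^{-C_1}$, and set $\varphi=0$ on $(-\infty,0)$. It has the properties stated in Section 2. ∎

## 4. Proof of Theorem 1

We use Gaussian concentration, the Gaussian log-Sobolev inequality, and two classical facts about $\mu\propto e^{-U}$ with $\nabla^2U\succeq\frac12I$:

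- The measure $\mu$, and its conditioning on any ball, have Poincaré constant at most $2$ (Brascamp–Lieb; see [BGL]).
- The measure $\mu$ is the image of $N(0,I)$ under a $\sqrt2$-Lipschitz map $\Xi$ (Caffarelli [Ca]).

Since $d\le R^2$, any fixed power of $d$ can be absorbed into $Ce^{-cR^2}$ by changing the constants. Write $\epsilon'=\epsilon+e^{-cR^2}$ and $B'=\{|x|\le R/2\}$. Normalize $V(0)=0$ and $p(0)=1$.

### Step 1. Replacing $\pi$ by a strongly log-concave measure

Put $W(x)=V(x)+S\cdot x-|x|^2/2$. On $B$,
$$|W|\le\eta R^2,\qquad |\nabla W|\le\eta R,\qquad \|\nabla^2W\|_{\rm op}\le\eta .$$
Fix a smooth function $\chi_0$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac34,\infty)$. Then $\chi(x)=\chi_0(|x|^2/R^2)$ satisfies $\|\nabla^j\chi\|_{\rm op}\le CR^{-j}$ for $j\le3$. Define, on all of $\mathbb R^d$,
$$U(x)=|x|^2/2-S\cdot x+\chi(x)W(x).$$
Then $U=V$ on $B'$. For small $c_0$, the product rule gives everywhere
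$$\|\nabla^2U-I\|_{\rm op}\le C\eta\le\tfrac12,\qquad \|\nabla^3U\|_{\rm op}\le C. \tag{2}$$

Let $Z\sim\mu\propto e^{-U}$ have mean $m$ and covariance $\Sigma\preceq2I$. We will use the integration by parts formula $\mathbb E[f\,\partial_jU]=\mathbb E\,\partial_jf$. It applies because $\mu$ has Gaussian tails, while each $f$ below and its gradient grow at most polynomially.

By (2), $\nabla U(x)=x-S+G(x)$ with $|G(x)|\le C\eta|x|\le|x|/2$. Since $\mathbb E\nabla U(Z)=0$, we have $m-S=-\mathbb EG(Z)$. Thus
$$(\mathbb E|Z|^2)^{1/2}\le|m|+\sqrt{2d}\le|S|+\tfrac12(\mathbb E|Z|^2)^{1/2}+\sqrt{2d}.$$
Similarly, the minimizer $\hat x$ of $U$ satisfies $\hat x-S=-G(\hat x)$. Hence
$$(\mathbb E|Z|^2)^{1/2}\le3\rho,\qquad |\hat x|\le2\rho,\qquad |m-S|+|\hat x-S|\le C\eta\rho. \tag{3}$$
The point $\hat x$ lies in the interior of $B'$. It is a strict local minimizer of the convex function $V$, so it is the unique minimizer of $V$. Gaussian concentration and (3) give $\mu(B'^c)\le e^{-cR^2}$.

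We need the same tail bound for $\pi$. On $|x|=R/2$,
$$V(x)\ge(1-\eta)R^2/8-|S|R/2\ge R^2/16 .$$
By convexity, on $\Theta\setminus B'$,
$$V(x)\ge R|x|/8\ge R^2/32+\sqrt d\,|x| .$$
If $v_d$ is the volume of the unit ball, then
$$\int e^{-\sqrt d|x|}dx=d!\,d^{-d/2}v_d\le{\rm vol}\{|x|\le\sqrt d\}.$$
On $\{|x|\le\sqrt d\}$ we have $V-\log p\le|S|\sqrt d+d+\sqrt d\le2\rho^2$. So $\pi$ is well defined, and
$$\pi(B'^c)\le e^{M+2\rho^2-R^2/32}\le e^{-R^2/64}.$$

Let $\pi',\mu'$ be the two measures conditioned on $B'$. Then $H(\pi,\pi')^2\le\pi(B'^c)$, and likewise for $\mu$. The function $f=\sqrt{d\pi'/d\mu'}$ is proportional to $\sqrt p$, so $|\nabla f|\le Lf/2$. Therefore
$$H(\pi',\mu')^2=1-\mathbb E_{\mu'}f\le{\rm Var}_{\mu'}f\le L^2/2 .$$
Altogether,
$$H(\pi,\mu)\le C\zeta. \tag{4}$$

### Step 2. Gaussian approximation at the mean

Put $Y=Z-m$ and $\mathcal E^2=\mathbb E\|\nabla^2U(Z)-I\|^2$. For $x\in B'$,
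$$\nabla^2U(x)-I=\big(\nabla^2V(0)-I+T[S]\big)+T[x-S]+\int_0^1(\nabla^3V(tx)-T)[x]\,dt. \tag{5}$$
The last term has norm at most $\omega|x|$. By (3) and $\Sigma\preceq2I$,
$$\mathbb E\|T[Z-S]\|^2=\|T[m-S]\|^2+\mathbb E\|T[Y]\|^2\le C(\eta\rho\|T\|_\star)^2+2\|T\|^2 .$$
Outside $B'$ we use $\|\nabla^2U-I\|\le\sqrt d$. We may also evaluate (5) at $\hat x$. Together with (3), these estimates give
$$\mathcal E\le C\epsilon',\qquad \|\hat A-I\|\le C\epsilon. \tag{6}$$

Define $D(x)=\nabla U(x)-(x-m)$. Then $\mathbb ED(Z)=0$ and $\nabla D=\nabla^2U-I$. Applying the Poincaré inequality to each coordinate gives $\mathbb E|D|^2\le2\mathcal E^2$. By the Gaussian log-Sobolev inequality,
$${\rm KL}\big(\mu\,\|\,N(m,I)\big)\le\tfrac12\mathbb E|D|^2\le\mathcal E^2. \tag{7}$$

Integration by parts gives $I-\Sigma=\mathbb E[DY^\top]$. Since $|\mathbb E[D_jY]|^2\le2\,\mathbb ED_j^2$, we also obtain
$$\|\Sigma-I\|\le2\mathcal E\le C\eta\sqrt d, \tag{8}$$
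where the last inequality uses (2).

### Step 3. Locating the mean

We claim that
$$|m-\hat x+b|\le C\epsilon'. \tag{9}$$

Let $(\mathsf B_t)$ be standard Brownian motion in $\mathbb R^d$, and let $P_t$ be its heat semigroup. The martingale $Z_t=(P_{1-t}\Xi)(\mathsf B_t)$ has $Z_0=m$ and $Z_1\sim\mu$. Each map $P_{1-t}\Xi$ is $\sqrt2$-Lipschitz. Hence the quadratic variation of $Z_t$ has a density $Q_t$ with
$$0\preceq Q_t\preceq2I,\qquad \int_0^1\mathbb EQ_t\,dt=\Sigma .$$
Also $\mathbb E|Z_t|\le3\rho$, so Gaussian concentration gives $\mathbb P(Z_t\notin B')\le e^{-cR^2}$ for every $t$.

Itô's formula for $\nabla U$ yields
$$0=\mathbb E\nabla U(Z_1)=\nabla U(m)+\tfrac12\int_0^1\mathbb E\,\nabla^3U(Z_t)[Q_t]\,dt .$$
Equivalently,
$$\nabla U(m)+b=-\tfrac12T[\Sigma-I]-\tfrac12\int_0^1\mathbb E\,(\nabla^3U(Z_t)-T)[Q_t]\,dt .$$
By (8), the first term has norm at most $C\eta\sqrt d\,\|T\|_\star$. In the second term, $\|Q_t\|\le2\sqrt d$. The quantity $\|\nabla^3U-T\|_\star$ is at most $\omega$ on $B'$, and at most $C\sqrt d+\|T\|$ elsewhere. Thus $|\nabla U(m)+b|\le C\epsilon'$.

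Finally, $\nabla U(m)=\bar A(m-\hat x)$, where $\bar A$ is the average of $\nabla^2U$ on the segment from $\hat x$ to $m$. So
$$m-\hat x+b=\bar A^{-1}(\nabla U(m)+b)+(I-\bar A^{-1})b .$$
We have $\|I-\bar A^{-1}\|_{\rm op}\le C\eta$ and $|b|\le\sqrt d\,\|T\|_\star$. This proves (9).

### Step 4. Proof of (a) and (c)

Write $\hat T=\nabla^3V(\hat x)$. Then
$$2(\hat x-b-\tilde x)=\hat A^{-1}(\hat T-T)[\hat A^{-1}]+\hat A^{-1}T[\hat A^{-1}-I]+(\hat A^{-1}-I)T[I].$$
Hence $|\hat x-b-\tilde x|\le C\sqrt d\,(\omega+\eta\|T\|_\star)\le C\epsilon$.

The formula for the KL divergence between Gaussians gives
$$H(N(m,I),N(a,I))\le|m-a|,\qquad H(N(a,I),N(a,\hat A^{-1}))\le C\|\hat A-I\| .$$
Part (a) now follows from (4), (6), (7) and (9).

By (9), $|m-\hat x|\ge|b|-C\epsilon'$. Part (c) follows from Lemma 6, (4), and the Lipschitz property of $\varphi$.

### Step 5. Proof of (b)

Put $K=\mathbb EY^{\otimes3}$. We show that
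$$\|K+\mathbb E\nabla^3U(Z)\|\le C\eta\,\mathcal E. \tag{10}$$

Fix an index $j$ and a symmetric matrix $A$ with $\|A\|=1$. Use $Y=\nabla U-D$ and $\mathbb EY=\mathbb ED=0$. Three integrations by parts give
$$\begin{aligned}
K[A]_j&=-\mathbb E[D_j\,Y^\top AY],\\
\mathbb E[D_j\,Y^\top AY]&=\mathbb E[\nabla D_j\cdot AY]-\mathbb E[D_j\,Y^\top AD],\\
\mathbb E[\nabla D_j\cdot AY]&=\mathbb E\nabla^3U[A]_j-\mathbb E[\nabla D_j\cdot AD].
\end{aligned}$$
Consequently,
$$(K+\mathbb E\nabla^3U)[A]_j=\mathbb E[\nabla D_j\cdot AD]+{\rm Cov}(D_j,\,Y^\top AD). \tag{11}$$
The Poincaré inequality and (2) give
$$\mathbb E|AD|^2\le2\,\mathbb E\|A\nabla D\|^2\le C\eta^2,$$
$${\rm Var}(Y^\top AD)\le2\,\mathbb E|AD+(\nabla D)AY|^2\le C\eta^2,$$
and ${\rm Var}\,D_j\le2\,\mathbb E|\nabla D_j|^2$. So (11) is at most $C\eta(\mathbb E|\nabla D_j|^2)^{1/2}$ in absolute value. For each $j$, take the supremum over $A$. Squaring and summing over $j$ proves (10).

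The conditional mean of $\nabla^3U(Z)$ given $Z\in B'$ lies in the convex hull defining $\tau$. Also $\tau\le d$ and $\|\nabla^3U\|\le Cd$. Therefore $\|\mathbb E\nabla^3U(Z)\|\ge\tau-Ce^{-cR^2}$. By (6) and (10),
$$\|K\|\ge\tau-C\eta\epsilon-Ce^{-cR^2}.$$
Lemma 6 and (4) give (b). ∎

## 5. Proofs of Theorems 2–4

**Lemma 7.** Suppose $\mathbb Ee^{u\cdot S}\le e^{|u|^2}$ for $|u|\le R$, and $R\ge C_0\sqrt{d+M}$. Then $\rho+\sqrt M\le c_0R$ with probability at least $1-e^{-cR^2}$. In a GLM, the moment hypothesis holds whenever $B\subset\Theta$ and $\eta\le1$.

*Proof.* For a unit vector $w$ and $0\le t\le2R$, Chernoff's bound gives $\mathbb P(w\cdot S>t)\le e^{-t^2/4}$. A $\frac12$-net of the sphere gives
$$\mathbb P(|S|>c_0R/2)\le5^de^{-c_0^2R^2/64}.$$
The first claim follows for large $C_0$.

In a GLM, $V(x)=\Psi(x)-S\cdot x$, where $\Psi$ is deterministic, $\Psi(0)=0$ and $\nabla\Psi(0)=0$. The likelihood ratio $e^{-V(u)}$ has mean one. Hence $\mathbb Ee^{u\cdot S}=e^{\Psi(u)}\le e^{|u|^2}$ on $B$. ∎

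**Lemma 8.** If $\sum_iw_iw_i^\top\preceq\Lambda I$, then
$$\Big\|\sum_ia_iw_i^{\otimes3}\Big\|_\star\le\Lambda\max_i|a_i||w_i| .$$

*Proof.* Let $|u|=\|A\|=1$. Then
$$\Big|\sum_ia_i(w_i\cdot u)\,w_i^\top Aw_i\Big|\le\max_i|a_i||w_i|\,\sum_i|w_i\cdot u|\,|Aw_i| .$$
The last sum is at most $\Lambda$ by Cauchy–Schwarz. ∎

### Proof of Theorem 2

In a GLM, $\nabla^2V(0)=I$. Hence $\eta\le\kappa R\le c_0$, and $\|\nabla^3V\|_{\rm op}\le\kappa\le1$ on $B$. By Lemma 7, (A) holds with the required probability. Apply Theorem 1(a) with $T=0$, for which $b=0$ and $\epsilon=\rho\kappa\le\kappa R$. ∎

### Proof of Theorem 3

We use Letwin's inequality [Le, Theorem 1.2]. If $\xi$ is a log-concave random vector with mean zero and identity covariance, then for every symmetric matrix $A$,
$${\rm Var}(\xi^\top A\xi)\le8\|A\|^2. \tag{12}$$
Up to the constant, this also follows from the recent proof of the KLS conjecture; see [BKL].

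Put $F=J/n$. Let $x\in\Theta$ correspond to $\theta$. Under $\theta$, the vector $F^{-1/2}(Y_1-\mathbb E_\theta Y_1)$ is log-concave. Its covariance is $A_x=\nabla^2V(x)$, and its third moment tensor is $\sqrt n\,\nabla^3V(x)$. Write this vector as $A_x^{1/2}\xi$. For symmetric $A$,
$$u\cdot\nabla^3V(x)[A]=n^{-1/2}\,{\rm Cov}\big(A_x^{1/2}u\cdot\xi,\ \xi^\top A_x^{1/2}AA_x^{1/2}\xi\big).$$
Cauchy–Schwarz and (12) give
$$\|\nabla^3V(x)\|_\star\le\sqrt{8/n}\;\|A_x\|_{\rm op}^{3/2}. \tag{13}$$

Follow a ray from $0$ inside $\Theta$, up to distance $\sqrt n/16$. As long as $\|A_x\|_{\rm op}\le2$, (13) gives
$$\|A_x-I\|_{\rm op}\le8|x|/\sqrt n\le\tfrac12 .$$
By continuity, the value $2$ is never reached.

The ray cannot leave $\Theta$ within this distance. Otherwise $\psi$ would be bounded up to the exit point. Fatou's lemma would then put that point in the natural parameter space, which is open.

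Thus $B\subset\Theta$ and $\kappa\le8/\sqrt n$. Theorem 2 gives the upper bound.

For the converse, the variables $-\theta_j$ are independent under the posterior, and each is Gamma with shape $n+1$. Standardize each to have variance one. A log-concave law on $\mathbb R$ with variance one has Poincaré constant at most $12$ [Bo], and this property tensorizes. The third central moment tensor is diagonal, with entries $2/\sqrt{n+1}$. Lemma 6 finishes the proof. ∎

This is the only use of (12). Replacing it by Klartag's earlier bound $C\log(d+1)$ on the Poincaré constant [Kl], the same proof gives the BvM theorem when $d\log(d+1)\ll n$.

### Proof of Theorem 4

Here $|x|^2=\sum_{j=0}^d\lambda_j(\theta_j/\theta_j^*-1)^2$. Define $w_j\in\mathbb R^d$ by
$$w_j\cdot x=\sqrt{\lambda_j}\,(\theta_j/\theta_j^*-1).$$
The map $x\mapsto(w_j\cdot x)_j$ is an isometry onto the hyperplane orthogonal to $(\sqrt{\theta_j^*})_j$. Hence
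$$\sum_jw_jw_j^\top=I,\qquad \sum_j\sqrt{\lambda_j}\,w_j=0,\qquad w_j\cdot w_k=\delta_{jk}-\sqrt{\theta_j^*\theta_k^*}.$$
In particular, $B\subset\Theta$. We have
$$V(x)=-\sum_jN_j\log\big(1+w_j\cdot x/\sqrt{\lambda_j}\big),\qquad S=\sum_jN_jw_j/\sqrt{\lambda_j}.$$
For $|u|\le R$, the inequality $e^t\le1+t+t^2$ on $[-1,1]$ gives
$$\mathbb Ee^{u\cdot S}=\Big(\sum_j\theta_j^*e^{u\cdot w_j/\sqrt{\lambda_j}}\Big)^n\le(1+|u|^2/n)^n\le e^{|u|^2}.$$

Work on the event of Lemma 7. Since $w_j\cdot S=(N_j-\lambda_j)/\sqrt{\lambda_j}$,
$$\sum_j(N_j/\lambda_j-1)^2\le|S|^2/\lambda\le R^2/\lambda .$$
So $N_j\asymp\lambda_j$ for all $j$. The matrix $\nabla^2V(0)-I=\sum_j(N_j/\lambda_j-1)w_jw_j^\top$ is a compression of a diagonal matrix, so its Hilbert–Schmidt norm is at most $R/\sqrt\lambda$. On $B$,
$$\nabla^3V(x)=-\sum_ja_j(x)w_j^{\otimes3},\qquad a_j(x)=\frac{2N_j}{(\sqrt{\lambda_j}+w_j\cdot x)^3}\asymp\lambda_j^{-1/2}.$$
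Lemma 8 gives $\sup_B\|\nabla^3V\|_\star\le C/\sqrt\lambda$. With $T=0$, both $\eta$ and $\epsilon$ are at most $CR/\sqrt\lambda$. Thus (A) holds, and Theorem 1(a) gives the upper bound.

If $\max_j\theta_j^*\le1/3$, then for every vector $a$,
$$\Big\|\sum_ja_jw_j^{\otimes3}\Big\|^2=\sum_ja_j^2\big[(1-\theta_j^*)^3+(\theta_j^*)^3\big]-\Big(\sum_ja_j(\theta_j^*)^{3/2}\Big)^2\ge\Big(\frac13-\frac19\Big)|a|^2 .$$
The inequalities $a_j\ge c\lambda_j^{-1/2}$ are preserved by convex combinations. So $\tau^2\ge c\sum_j\lambda_j^{-1}$, and Theorem 1(b) gives the lower bound. ∎

## 6. Proof of Theorem 5

Constants may now depend on $r$ and $s$, and "w.h.p." means with probability tending to one. Choose $s$ so that $R\ge C_0\sqrt{d+M}$ and $\zeta\le L+1/n$. This is possible because $M=O(d)$ and $d\ge\log n$. Put
$$\mathbf e=\theta^*/r,\qquad g_i=X_i\cdot\mathbf e,\qquad t_i=\psi'''(rg_i),\qquad z_i=J^{-1/2}X_i,\qquad q=(d+\sqrt n)/n .$$
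Then $\epsilon_n=q\sqrt d$, and for $k=2,3$,
$$\nabla^kV(x)=\sum_i\psi^{(k)}(rg_i+z_i\cdot x)\,z_i^{\otimes k}.$$
We apply Theorem 1 with $T=\nabla^3V(0)=\sum_it_iz_i^{\otimes3}$. We also write $T_0=\sum_it_iX_i^{\otimes3}$.

### Step 1. Three facts about the design

First, the vectors $\sqrt{\psi''(rg_i)}\,X_i$ are uniformly sub-Gaussian and $d=o(n)$. Bernstein's inequality and a net of the sphere give
$$\|J/n-F\|_{\rm op}=o_P(1),\qquad F=\alpha_0(I-\mathbf e\mathbf e^\top)+\alpha_2\mathbf e\mathbf e^\top\succ0. \tag{14}$$

Second, w.h.p., for all $k\ge1$, all index sets $\mathcal I$ of size $k$, and all unit vectors $v$,
$$\sum_{i\in\mathcal I}(X_i\cdot v)^2\le C\big(d+k\log(en/k)\big). \tag{15}$$
Indeed, a $k\times d$ standard Gaussian matrix has operator norm above $\sqrt k+\sqrt d+t$ with probability at most $e^{-t^2/2}$. Take $t^2=2d+4k\log(en/k)$. A union bound over $\mathcal I$ and $k$ leaves failure probability at most $e^{-d}$.

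The cases $k=1$ and $k=n$ of (15), together with (14), give w.h.p.
$$\max_i|z_i|^2\le Cd/n,\qquad \sum_iz_iz_i^\top\preceq CI. \tag{16}$$
Since $\psi'''$ is bounded, Lemma 8 then gives
$$\sup_x\|\nabla^3V(x)\|_\star\le C\sqrt{d/n},\qquad \|T_0\|_\star\le Cn\sqrt d. \tag{17}$$

Third, we use the following consequence of [ALPT, Theorem 1]. Let $v_1,\dots,v_N\in\mathbb R^\ell$ be independent, with $N\ge\ell$. Suppose that all their unit linear forms have sub-exponential norm at most $C$, and that
$$\mathbb P\big(\max_i|v_i|>C(N\ell)^{1/4}\big)\le e^{-\sqrt\ell}.$$
Then $\sum_iv_iv_i^\top\preceq C'NI$ with probability at least $1-2e^{-c\sqrt\ell}$.

Apply this to $v_i=X_iX_i^\top-I$, with $\ell=d^2$ and $N=\max(n,d^2)$, adding independent copies if needed. The linear forms are centred Gaussian quadratic forms with Hilbert–Schmidt norm at most one, so they are uniformly sub-exponential. For the second hypothesis, use
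$$\|v_i\|\le|X_i|^2+\sqrt d,\qquad \mathbb P(|X_i|^2>2d+4t)\le e^{-t},$$
with $t=d+\log N\le5(N\ell)^{1/4}$.

It follows that, w.h.p., $\|\sum_{i\le n}a_i(X_iX_i^\top-I)\|\le C(d+\sqrt n)|a|$ for every $a\in\mathbb R^n$. By (14),
$$\Big\|\sum_ia_iz_iz_i^\top\Big\|\le C\Big(\frac{\sqrt d}n\Big|\sum_ia_i\Big|+q|a|\Big). \tag{18}$$
Apply (18) to the coefficients $a_iz_{ik}$, square, and sum over the coordinate $k$. Using (16) and $q^2\ge1/n$, we get
$$\Big\|\sum_ia_iz_i^{\otimes3}\Big\|^2\le C\Big(\frac d{n^2}\Big|\sum_ia_iz_i\Big|^2+q^2\sum_ia_i^2|z_i|^2\Big)\le C\epsilon_n^2\,\frac{|a|^2}n. \tag{19}$$
In particular, $\|T\|\le C\epsilon_n$.

### Step 2. Upper bounds on $\eta$, $\omega$ and $\epsilon$

For $x\in B$ and $k\in\{2,3\}$, put
$$a_i=\psi^{(k)}(rg_i+z_i\cdot x)-\psi^{(k)}(rg_i).$$
Both $\psi''$ and $\psi'''$ are bounded and Lipschitz. By (16),
$$\max_i|a_i|\le C,\qquad |a|\le C|x|\le C\sqrt d. \tag{20}$$

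Take $k=2$ and a unit vector $v$. Order the numbers $(X_i\cdot v)^2$ as $y_1\ge\dots\ge y_n$. By (15),
$$\sum_{j\le d}y_j\le Cd\log(en/d)\le C\sqrt{nd},\qquad y_j\le C\log(en/j)\quad(j>d).$$
Thus $\sum_{j>d}y_j^2\le Cn$. Use the first bound in (20) on the $d$ largest terms, and Cauchy–Schwarz on the rest. This gives $\sum_i|a_i|(X_i\cdot v)^2\le C\sqrt{nd}$, uniformly in $x$ and $v$. By (14),
$$\eta\le C\sqrt{d/n}. \tag{21}$$
By (17), (21) and Lemma 7 applied conditionally on the design, (A) holds w.h.p.

Now take $k=3$, so that $\nabla^3V(x)-T=\sum_ia_iz_i^{\otimes3}$. For a unit vector $u$, the vector $(a_i\,z_i\cdot u)_i$ has $\ell_1$ norm at most $C\sqrt d$ and $\ell_2$ norm at most $C$. By (18),
$$\omega\le C(d/n+q)\le Cq .$$
Also, by (19) and (20),
$$\sup_B\|\nabla^3V-T\|\le C\epsilon_n\sqrt{d/n}=o(\epsilon_n). \tag{22}$$

Given the design, $S$ has mean zero and covariance $I$. So the conditional mean of $\|T[S]\|^2$ is $\|T\|^2$. Since $\nabla^2V(0)=I$ and $\rho\le C\sqrt d$ w.h.p., we conclude that
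$$\epsilon\le\|T\|+\|T[S]\|+C\sqrt d\,(q+d/n)=O_P(\epsilon_n). \tag{23}$$
Theorem 1(a) proves (i), for both $J$ and $\hat J$.

### Step 3. The size of the shift

We have $b=\frac12J^{-1/2}T_0[J^{-1}]$. By (17), $|T_0[A]|\le Cnd\,\|A\|_{\rm op}$ for every matrix $A$. So (14) gives
$$b=\tfrac12n^{-3/2}F^{-1/2}T_0[F^{-1}]+o_P(d/\sqrt n),$$
with the error measured in Euclidean norm.

The vector $T_0[F^{-1}]=\sum_it_i(X_i^\top F^{-1}X_i)X_i$ is an i.i.d. sum. Its mean is
$$n\,\mathbb E\Big[g\psi'''(rg)\Big(\frac{g^2}{\alpha_2}+\frac{d-1}{\alpha_0}\Big)\Big]\mathbf e=n\Big(\frac{\alpha d}{\alpha_0}+O(1)\Big)\mathbf e .$$
Its mean squared deviation from this vector is at most $Cnd^3=o(n^2d^2)$. Therefore
$$|b|=(\beta+o_P(1))\,d/\sqrt n. \tag{24}$$
Since $t\psi'''(t)<0$ for $t\ne0$, we have $\alpha<0$ and $\beta>0$.

To prove (iii), it suffices to consider subsequences on which $d/\sqrt n$ is bounded or tends to infinity.

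In the first case $\epsilon_n\to0$, so Theorem 1(a) gives ${\rm TV}(\pi,N(\hat x-b,I))=o_P(1)$. Now use (24) and
$${\rm TV}\big(N(\hat x-b,I),N(\hat x,I)\big)=2\Phi(|b|/2)-1 .$$
By (6), replacing $N(\hat x,I)$ by $N(\hat x,\hat A^{-1})$ changes the distance by $o_P(1)$.

In the second case, $\epsilon_n=o(d/\sqrt n)$. Hence $|b|-C\epsilon\to\infty$ in probability. By Theorem 1(c), the TV distance tends to one for either covariance. This proves (iii).

### Step 4. The size of the third derivative

We show that $\|T\|\ge c\epsilon_n$ w.h.p. By (24), w.h.p.,
$$\|T\|\ge\|T\|_\star\ge2|b|/\sqrt d\ge c\sqrt{d/n}.$$

For the other term of $\epsilon_n$, let $X_i'$ be the projection of $X_i$ onto $\mathbf e^\perp$. It is independent of $t_i$. Projecting $T_0$ in all three indices gives
$$\|T_0\|^2\ge\sum_it_i^2|X_i'|^6+2\sum_{i<j}t_it_j(X_i'\cdot X_j')^3 .$$
The first sum has mean at least $cnd^3$ and variance at most $Cnd^6$.

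The terms of the second sum are centred and pairwise uncorrelated. To see this, change the sign of one $X_i'$ whose index belongs to exactly one of the pairs in question. Each term has second moment at most $15\|\psi'''\|_\infty^4\,\mathbb E|X_1'|^6\le Cd^3$. So the second sum is $O_P(nd^{3/2})=o_P(nd^3)$.

Hence $\|T_0\|^2\ge cnd^3$ w.h.p. By (14),
$$\|T\|\ge cn^{-3/2}\|T_0\|\ge cd^{3/2}/n .$$

By (22), it follows that $\tau\ge c\epsilon_n$ w.h.p. By (21) and (23), $\eta\epsilon=o_P(\epsilon_n)$. Theorem 1(b) proves (ii). ∎
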